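\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Isometric embeddings of parallelizable manifolds]{Smooth isometric embeddings of parallelizable manifolds in dimension $n(n+1)/2+1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
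We prove that every smooth parallelizable Riemannian manifold of dimension $n$, compact or not, has a $C^\infty$ isometric embedding into the Euclidean space of dimension $n(n+1)/2+1$. This answers a question of Gromov. In particular, every orientable Riemannian three-manifold embeds isometrically into $\rr^7$. The normal components of a variation enter the linearized equations without derivatives, and a rank condition allows us to solve for all of them but one. Under this condition an approximate solution can be corrected to an exact one. We produce the rank condition on the whole manifold by finitely many corrugations, whose consecutive frequency ratios decrease.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with the number of dimensions needed to realize a smooth Riemannian manifold $(M^n,g)$ as a smooth submanifold of a Euclidean space. A map $f:M\to\rr^q$ is isometric when
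\begin{equation}
\label{eq:iso}
df\cdot df=g,
\end{equation}
a system of $s_n=n(n+1)/2$ equations in $q$ unknowns. Janet \cite{Janet} and Cartan \cite{Cartan} solved it locally for analytic metrics with $q=s_n$. For $q<s_n$ a generic smooth metric has no smooth solution, even locally \cite{GR}. Global smooth solutions were found by Nash \cite{Nash56}. His dimension was lowered to $s_n+2n+3$ by Gromov \cite{Gromov86} and to $\max\{s_n+2n,s_n+n+5\}$ by G\"unther \cite{Gunther}. These proofs use free maps, whose first and second derivatives are linearly independent, and such maps exist only for $q\ge s_n+n$.

Gromov asked whether one unknown more than the number of equations is enough, in particular for parallelizable manifolds; see \cite{Gromov17}. Our main result, Theorem~\ref{thm:main}, states that \emph{every smooth parallelizable Riemannian $n$-manifold has a $C^\infty$ isometric embedding into $\rr^q$ with}
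\begin{equation}
\label{eq:q}
q=\frac{n(n+1)}{2}+1.
\end{equation}
Neither compactness nor completeness is assumed. When $M$ is closed, every short embedding into $\rr^q$ is a uniform limit of smooth isometric embeddings. The dimension \eqref{eq:q} is optimal for $n=2$, and by \cite{GR} it exceeds the optimal one by at most one for any $n$. We do not treat non-parallelizable manifolds or the real analytic category.

The results known to us for $q<s_n+n$ concern surfaces, or are local or perturbative. Poznyak \cite{Poznyak} immersed compact discs into $\rr^4$; see also \cite[\S~3.2.4]{Gromov86}. The recent preprint \cite{OpenAI4} obtains immersions of all closed surfaces into $\rr^4$, and \cite{OpenAI3} gives a smooth metric with no local immersion into $\rr^3$. For the local problem in higher dimensions we refer to \cite{BGY,Long} and to the preprint \cite{Wang} quoted in \cite{Long}. De Leo \cite{DeLeo} showed that the metric induced by a generic map whose derivatives of order one and two span $\rr^q$ can be perturbed freely when $q\ge s_n+n-\sqrt{n/2}+1/2$.

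We use a rank condition that resembles, and is named after, the \emph{strong regularity} used by Citti, Giovannardi and Ritor\'e \cite{CGR} to deform submanifolds of fixed degree. They separate the unknowns of a linearized first order constraint into those which are differentiated and the \emph{controls}, which are not. If the matrix of the controls has full rank, some controls can be solved for and the others stay free. The linearization of \eqref{eq:iso} has the same form,
\[
X_iy_j+X_jy_i+(By)_{ij}+(Aw)_{ij},
\]
where $y$ is the tangent part of the variation and the controls $w$ are its normal part. In dimension \eqref{eq:q} the matrix $A$ cannot be onto. However, for a variation oscillating in a direction $\xi$ only the restriction of $Aw$ to $\xi^\perp$ matters. This is a matrix with $s_{n-1}$ rows and $s_{n-1}+1$ columns. When it has full rank exactly one control stays free, and we use it to increase the metric. For isometric immersions this rank condition is classical: it says that $\xi$ is not characteristic \cite{Janet,BGY}.

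The proof has two parts. In Theorem~\ref{thm:exact} we correct a strongly regular approximate solution. If, in suitable units, its second derivatives have size $T\le1$ and vary at unit frequency, then a metric error equal to a small multiple of $T^2$ can be removed, and the multiple does not depend on $T$. The argument combines oscillatory expansions, the smoothing of Nash \cite{Nash56} and the adjustment of amplitudes of K\"all\'en \cite{Kallen}. We have not been able to compare it with the proofs in \cite{OpenAI4,Wang}. We claim no priority for a correction scheme of this kind, or for the local case of Theorem~\ref{thm:main}.

The second part, Proposition~\ref{prop:approx}, is the main new step. We take a map whose metric is prescribed only up to a small uniform error, as provided by the $C^1$ theory of Nash \cite{Nash54}. Then we add $s_{n-1}$ corrugations, each of which raises by one the rank of the second fundamental form. Their errors cannot be corrected along the way, since the intermediate maps are not strongly regular. For this reason we give all the corrugations the same curvature, and take each ratio of consecutive frequencies much larger than the \emph{later} ones. All the errors then fall below the threshold of Theorem~\ref{thm:exact}. The profile we use is a version with several phases of the corrugation of Kuiper \cite{Kuiper}, in the form involving a Bessel function found in \cite{CDS}.

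Section~\ref{sec:prelim} fixes the notation and a variable unit of length on $M$. In Section~\ref{sec:linear} we define strong regularity and solve the linearized system for oscillating data. Approximate solutions are corrected in Section~\ref{sec:exact} and constructed in Section~\ref{sec:approx}. The embedding theorem and some examples are given in Section~\ref{sec:main}.

\section{Preliminaries}
\label{sec:prelim}

Manifolds are connected and second countable, and smooth means $C^\infty$. An embedding is an immersion which is a homeomorphism onto its image. Throughout the paper
\[
n\ge2,\qquad L=s_{n-1},\qquad q=s_n+1=n+L+1,
\]
and $(M,g)$ is an $n$-dimensional Riemannian manifold without boundary, with a global orthonormal frame $E_1,\ldots,E_n$. Matrices carry the operator norm. We denote by $\eta^1,\ldots,\eta^L\in\rr^n$ the vectors $e_i$, $i\le n-1$, and $e_i+e_j$, $i<j\le n-1$. The matrices $\eta^l\otimes\eta^l$ form a basis of the symmetric matrices with vanishing last row.

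For an $n$-tuple $P=(P_1,\ldots,P_n)$ of maps $M\to\rr^q$ we put
\[
G(P)=(P_i\cdot P_j)_{i,j}.
\]
A map $f$ is isometric if and only if $G(Ef)=I$, where $Ef=(E_1f,\ldots,E_nf)$. If the $P_i$ are pointwise independent, a \emph{normal frame} of $P$ is a smooth orthonormal family $N=(N_1,\ldots,N_{L+1})$ orthogonal to them. For $P'$ close to $P$, the Gram--Schmidt process applied to $(P',N)$ gives a normal frame $\Gamma(P',N)$ of $P'$. The function $\Gamma$ is smooth, and $\Gamma(P,N)=N$.

\subsection{Scales}
Given a smooth positive function $\ell$ on $M$, we set
\[
X_i=\ell E_i,\qquad b_i=E_i\ell,\qquad \nabla_iu=E_i(\ell u)=X_iu+b_iu.
\]
Replacing $f$ by $f+\ell u$ changes $P=Ef$ into $P+\nabla u$. For any $P$ and $u$ we have
\begin{equation}
\label{eq:parts}
P_i\cdot\nabla_ju=\nabla_j(P_i\cdot u)-(X_jP_i)\cdot u.
\end{equation}

\begin{lemma}
\label{lem:scale}
There is an integer $J=J(n)$ with the following property. Let $\Phi$ be a smooth vector valued function on $M$, let $\vartheta>0$ be continuous, and let $R\ge1$, $\eps>0$, $r\in\mathbb{N}$. Then there are a smooth function $0<\ell<\vartheta$ and charts $x_\alpha$, mapping open sets $B_\alpha$ onto $B(0,4R)\subset\rr^n$, such that
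\begin{enumerate}
\item[(i)] the sets $\{|x_\alpha|<R\}$ cover $M$, and the family $(B_\alpha)$ is locally finite and splits into $J$ subfamilies of pairwise disjoint sets;
\item[(ii)] in every chart, the coefficients of $X_i-\partial_i$ and the functions $b_i$ and $X_i\Phi$ have $C^r$ norm at most $\eps$, and for each $k$ their $C^k$ norms are bounded independently of $\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a locally finite partition of unity $(\varphi_m)_{m\ge1}$ with compact supports, and a locally finite family of compact neighborhoods $K_m$ of these supports. We let $\ell=\sum c_m\varphi_m$ with small constants $c_m>0$. Each $c_m$ affects only finitely many of the $K_{m'}$. Hence we can make the $C^{r+m+1}$ norm of $\ell$ on $K_m$ as small as we wish, for all $m$ simultaneously.

Put $\Psi_p(y)=\exp_p(\sum y_iE_i)$, and consider at $p$ the parametrization $x\mapsto\Psi_p(\ell(p)x)$, $|x|<4R$. In these coordinates
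\[
X_i=\frac{\ell(\Psi_p(\ell(p)x))}{\ell(p)}\sum_ja_{ij}(p,\ell(p)x)\,\partial_j,
\]
where $a_{ij}$ is smooth, independent of $\ell$, and $a_{ij}(p,0)=\delta_{ij}$. For $p\in\supp\varphi_m$, the $C^k$ norms in (ii) therefore tend to zero with the $C^{k+1}$ norm of $\ell$ on $K_m$. We arrange that they are at most $\eps$ for $k=r+m$. This gives (ii) for all centers $p$, since for a fixed $k$ the remaining centers lie in a compact set. We also arrange that $\ell<\vartheta$, that $|d\ell|\le1/(100R)$, and that $\Psi_p$ is a $2$-bi-Lipschitz diffeomorphism from the ball of radius $100R\ell(p)$ onto the corresponding metric ball.

Choose a maximal family of disjoint balls $B(p_\alpha,R\ell(p_\alpha)/4)$ and let $B_\alpha=B(p_\alpha,4R\ell(p_\alpha))$. If two balls $B(p,4R\ell(p))$ and $B(p',4R\ell(p'))$ meet, then $\ell(p')\le2\ell(p)$. By maximality the balls $B(p_\alpha,R\ell(p_\alpha))$ cover $M$. Comparing volumes, each $B_\alpha$ meets fewer than $J(n)$ of the others. Assigning the $B_\alpha$ to subfamilies one after another, we get (i).
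\end{proof}

A function $\ell$ with charts satisfying (i) and (ii), the condition on $\Phi$ being omitted, is called a \emph{scale of order $r$ and accuracy $\eps$}. We always take $\eps$ below a small constant depending on $n$. For $c=1,\ldots,J$, let $\Omega_c$ be the union of the $c$-th subfamily and $x^c:\Omega_c\to\rr^n$ the map given by its charts. Fix $\chi\in C_0^\infty(B(0,2),[0,1])$ equal to $1$ on $B(0,1)$, and define
\[
\chi_c=\chi(x^c/R),\qquad \phi_c=\chi_c\Big(\sum_{c'}\chi_{c'}^2\Big)^{-1/2},
\]
extended by zero. Then $\max_c\chi_c=1$ and $\sum_c\phi_c^2=1$ on $M$.

\subsection{Norms and smoothing}
Once a scale is fixed, we let
\[
[u]_k=\max_{i_1,\ldots,i_k}\sup|X_{i_1}\cdots X_{i_k}u|,\qquad \|u\|_k=\max_{j\le k}\,[u]_j,
\]
and we call a smooth function \emph{bounded} if all these norms are finite. The norm $\|\cdot\|_k$ is equivalent to the supremum of the $C^k$ norms in the charts.

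Let $\varrho$ be a real Schwartz function whose Fourier transform is $1$ near the origin, and $\varrho_\mu=\mu^n\varrho(\mu\,\cdot)$. Put $S_\mu u=\sum_c\phi_c\,(\varrho_\mu*(\phi_cu))$, where the convolution is computed separately in each chart. The usual Euclidean estimates give, for $\mu\ge1$ and $j\le k$,
\begin{equation}
\label{eq:smooth}
\begin{gathered}
\|S_\mu u\|_k\le C_k\mu^{k-j}\|u\|_j,\qquad \|u-S_\mu u\|_j\le C_k\mu^{j-k}\|u\|_k,\\
\|uv\|_k\le C_k(\|u\|_0\|v\|_k+\|u\|_k\|v\|_0).
\end{gathered}
\end{equation}
If $k$ does not exceed the order of the scale, $C_k$ depends only on $n$ and $k$.

For $a,\mu>0$ we write
\[
u=O_\mu(a)\quad\text{when}\quad [u]_k\le C_k\,a\,\mu^k.
\]
The range of $k$ and the dependence of the constants will be specified in each section. We have $O_\mu(a)O_\mu(a')=O_\mu(aa')$ and $X_iO_\mu(a)=O_\mu(a\mu)$, and $O_\mu(a)$ implies $O_\la(a)$ for $\la\ge\mu$. If $F$ is smooth, $u=O_\mu(1)$ and $v=O_\mu(a)$ with $a\le1$, then $F(u)=O_\mu(1)$ and $F(u+v)-F(u)=O_\mu(a)$, provided the segments $[u,u+v]$ stay in a fixed compact subset of the domain of $F$.

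\section{The structure of the linearized system}
\label{sec:linear}

\subsection{Strong regularity}
Let $P$ have a normal frame $N$, and let $0<T\le1$. We consider the normalized linearization of $G$,
\[
(\mathcal{L}v)_{ij}=T^{-1}(P_i\cdot\nabla_jv+P_j\cdot\nabla_iv).
\]
Let $(P_i^*)$ be the basis dual to $(P_i)$ in their span, and write $v=T\sum y_iP_i^*+\sum w_lN_l$. By \eqref{eq:parts},
\begin{equation}
\label{eq:system}
(\mathcal{L}v)_{ij}=X_iy_j+X_jy_i+(By)_{ij}+(Aw)_{ij},
\end{equation}
where
\begin{align*}
(By)_{ij}&=b_iy_j+b_jy_i-(X_iP_j+X_jP_i)\cdot\textstyle\sum_ky_kP_k^*,\\
(Aw)_{ij}&=-T^{-1}(X_iP_j+X_jP_i)\cdot\textstyle\sum_lw_lN_l.
\end{align*}
These operators and the dot product are extended complex linearly.

\begin{definition}
We call $P$ \emph{strongly regular in the direction} $\xi\in\rr^n\setminus\{0\}$, at a point of $M$, if the map sending $w\in\rr^{L+1}$ to the restriction of the quadratic form $Aw$ to $\xi^\perp$ has rank $L$.
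\end{definition}

This is equivalent to the surjectivity of
\[
\Sigma_\xi(y,w)=\ii(\xi\otimes y+y\otimes\xi)+Aw
\]
as a map from $\cc^n\times\cc^{L+1}$ to the complex symmetric matrices. The kernel of $\Sigma_\xi$ is then a line. We shall obtain strong regularity from the last condition in the next definition.

\begin{definition}
\label{def:approx}
Fix a scale of order $r\ge1$ and accuracy $\sigma$. A bounded $P^\circ$, with a bounded normal frame $N^\circ$, is an \emph{approximate solution of size $T\in(0,1]$ and type $(r,K,\delta_0,\sigma)$} if
\begin{gather}
\|X_jP_i^\circ\|_r\le KT,\qquad \|N^\circ\|_r\le K,\label{eq:a1}\\
\|G(P^\circ)-(1-T^2\delta_0^2)I\|_r\le\sigma T^2,\label{eq:a2}\\
\Big\|X_jP_i^\circ-T\sum_{l=1}^L\rho_l\,\eta^l_i\eta^l_j\,N_l^\circ\Big\|_0\le\sigma T,\label{eq:a3}
\end{gather}
for some functions $\rho_l$ with $K^{-1}\le\rho_l\le K$.
\end{definition}

In this section and the next one $P^\circ$ is such an approximate solution with $\delta_0,\sigma\le\eps_0$, where $\eps_0>0$ is a small number depending only on $n$ and $K$. The symbol $O_\mu$ refers to all $k\ge0$, and $m\ge1$ is an integer. Constants depend on $n,K,m,k$ and on bounds for finitely many derivatives of the \emph{data}. By data we mean the coefficients of the $X_i$ in the charts, $b_i$, $T^{-1}X_jP^\circ_i$ and $N^\circ$. The number of derivatives involved depends only on $n,m,k$. The constants depend on nothing else. In particular, when this number is at most $r$, they depend only on $n,K,m,k$.

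\subsection{Oscillating solutions}
\label{ssc:osc}
Let $1\le\mu\le\la$ and $\kappa=\mu/\la$. Given a bounded $Q$ with $\|Q\|_1\le\eps_0$, we put
\[
\tilde P=P^\circ+TS_\mu Q,\qquad \tilde N=\Gamma(\tilde P,N^\circ),
\]
and we take $\mathcal{L},A,B,\Sigma_\xi$ to be those of $(\tilde P,\tilde N)$. By \eqref{eq:smooth}, the functions $\tilde P$, $\tilde N$, $T^{-1}X_j\tilde P_i$, $A$ and $B$ are $O_\mu(1)$. Moreover $\|S_\mu Q\|_1\le C\eps_0$, so that \eqref{eq:a3} gives
\begin{equation}
\label{eq:A}
\Big|Aw+2\sum_{l=1}^L\rho_lw_l\,\eta^l\otimes\eta^l\Big|\le C(n,K)\,\eps_0|w|.
\end{equation}

We now choose the phases. Fix $\zeta^1,\ldots,\zeta^{s_n}\in\rr^n$ with nonzero last components, such that the $\zeta^\iota\otimes\zeta^\iota$ form a basis of the symmetric matrices and add up to $I$. They can be obtained from the vectors $e_i$, $e_i+e_j$ by a linear map followed by a generic rotation. For each of the $Js_n$ pairs $p=(c,\iota)$ define on $\Omega_c$
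\[
\psi_p=m_p\,\zeta^\iota\cdot x^c,\qquad \xi^p=(X_1\psi_p,\ldots,X_n\psi_p),
\]
where the real constants $m_p$ are such that the numbers $m_p\zeta^\iota_n$ are $1,2,\ldots,Js_n$. A \emph{phase} is any of the functions
\[
\psi_p,\qquad \psi_p+\psi_{p'},\qquad \psi_p-\psi_{p'}\quad(p\ne p'),
\]
on its natural domain; in the sums we allow $p=p'$. Since $|\xi^p-m_p\zeta^\iota|\le C(n)\eps_0$, the gradient $\xi=(X_i\psi)_i$ of a phase $\psi$ satisfies $|\xi|\le C(n)$ and $|\xi_n|\ge1/2$.

On $\Omega_c$ every symmetric matrix is uniquely written as $h=\sum_\iota\Lambda_p(h)\,\xi^p\otimes\xi^p$. There is $c_0(n)>0$ such that $\Lambda_p(h)\ge c_0$ if $|h-I|\le c_0$. For these $h$, the amplitudes $a_p(h)=\phi_c\Lambda_p(h)^{1/2}$ depend smoothly on $h$ and satisfy
\begin{equation}
\label{eq:decomp}
\sum_pa_p(h)^2\,\xi^p\otimes\xi^p=h\quad\text{on }M.
\end{equation}

\begin{lemma}
\label{lem:linear}
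Let $\psi$ be a phase with gradient $\xi$. Then on the domain of $\psi$:
\begin{enumerate}
\item[(i)] $\Sigma_\xi$ has a right inverse $\mathcal{S}_\psi=O_\mu(1)$, and its kernel is spanned by a section $z_\psi=O_\mu(1)$ whose $w$-component is a real unit vector;
\item[(ii)] there is a linear differential operator $\mathcal{V}_\psi$, with values in $\cc^q$, such that for $z=(y,w)=O_\mu(1)$
\[
\mathcal{V}_\psi z=\sum_lw_l\tilde N_l+O_\mu(\kappa),\qquad
\mathcal{L}(e^{\ii\la\psi}\mathcal{V}_\psi z)=e^{\ii\la\psi}\big(\Sigma_\xi z+O_\mu(\kappa^m)\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the equation
\[
\ii(\xi\otimes y+y\otimes\xi)-2\sum_{l=1}^L\rho_lw_l\,\eta^l\otimes\eta^l=F.
\]
Its last row determines $y$, because $|\xi_n|\ge1/2$, and the other entries then determine $w_1,\ldots,w_L$. The solution is bounded by $C(n,K)|F|$. By \eqref{eq:A}, for $\eps_0$ small the restriction of $\Sigma_\xi$ to $\{w_{L+1}=0\}$ is invertible with a similar bound. We call its inverse $\mathcal{S}_\psi$. It is $O_\mu(1)$ since $\Sigma_\xi$ is. The control $w_{L+1}$ remains free, and we take the element of the kernel with $w_{L+1}=1$. For this element $(\ii y,w)$ is real, because $A$ is real. Dividing by $|w|$ we get $z_\psi$.

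For (ii), put
\[
Vz=\frac{T}{\la}\sum_iy_i\tilde P_i^*+\sum_lw_l\tilde N_l,\qquad
(\mathcal{E}z)_{ij}=\frac1\la\big(X_iy_j+X_jy_i+(By)_{ij}\big).
\]
By \eqref{eq:system},
\[
e^{-\ii\la\psi}\mathcal{L}(e^{\ii\la\psi}Vz)=(\Sigma_\xi+\mathcal{E})z=\Sigma_\xi(1+\mathcal{S}_\psi\mathcal{E})z.
\]
The operator $\mathcal{S}_\psi\mathcal{E}$ maps $O_\mu(a)$ to $O_\mu(\kappa a)$, and $T/\la\le\kappa$. Hence $\mathcal{V}_\psi=V\sum_{j=0}^{m-1}(-\mathcal{S}_\psi\mathcal{E})^j$ has both properties.
\end{proof}

\section{Correction of approximate solutions}
\label{sec:exact}

The free control gives solutions of $\mathcal{L}v=0$ up to a very small error. Their quadratic effect on the metric can be prescribed, as follows.

\begin{lemma}
\label{lem:step}
Let $Q$ and $h$ be bounded, with $h$ symmetric, $\|Q\|_1\le\eps_0$ and $\|h-I\|_0\le\eps_0$, and set $P=P^\circ+TQ$. Let $1\le\mu\le\la$ and $0<\delta\le1/\la$, and assume that $\kappa=\mu/\la\le1/C_m$. Then there is a bounded $v:M\to\rr^q$ such that $v$ and
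\[
\Delta=T^{-2}\big(G(P+T\nabla v)-G(P)\big)
\]
satisfy, for all $k\ge0$,
\begin{gather}
\|v\|_k\le C_{m,k}\,\delta\la^{k-1},\qquad \|\Delta\|_k\le C_{m,k}\,\delta\,(\la^k+\|Q\|_k),\label{eq:s1}\\
\|\Delta-\delta^2h\|_0\le C_m\big(\delta^3\la+\kappa^m+\mu^{-m}(\|Q\|_m+\delta^2\|h\|_m)\big).\label{eq:s2}
\end{gather}
\end{lemma}

\begin{proof}
We keep the notation of \S~\ref{ssc:osc}. Let $\tilde h=I+S_\mu(h-I)$. Then $\tilde h=O_\mu(1)$, and $\|\tilde h-I\|_0\le c_0/2$ if $\eps_0$ is small. Given real functions $a_p=O_\mu(1)$ with $\supp a_{(c,\iota)}\subset\supp\chi_c$, define
\[
v'=\frac{\sqrt2}{\la}\re\sum_pe^{\ii\la\psi_p}\,\mathcal{V}_{\psi_p}(a_pz_{\psi_p}).
\]
Differential operators do not enlarge supports, so every term extends smoothly by zero. By Lemma~\ref{lem:linear} we have $v'=O_\la(1/\la)$, $\mathcal{L}v'=O_\la(\kappa^m)$ and
\[
\nabla_jv'=\sqrt2\re\sum_pe^{\ii\la\psi_p}W_j^p,\qquad W_j^p=\ii\,\xi_j^pa_p\nu_p+O_\mu(\kappa),
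\]
where $\nu_p$ is a real unit vector and $W^p_j$ is linear in $a_p$. Expanding the products,
\begin{equation}
\label{eq:quad}
G(\nabla v')=\sum_pa_p^2\,\xi^p\otimes\xi^p+\mathcal{B}(a,a)+\re\sum_\psi e^{\ii\la\psi}F_\psi.
\end{equation}
The first two terms are $\sum_p\re(W_i^p\cdot\overline{W_j^p})$. The operator $\mathcal{B}$ is bilinear and maps $O_\mu(\alpha)\times O_\mu(\alpha')$ to $O_\mu(\kappa\alpha\alpha')$. The last sum runs over the phases $\psi_p\pm\psi_{p'}$, and $F_\psi=O_\mu(1)$ is symmetric and supported in the domain of $\psi$.

To choose the amplitudes we follow \cite{Kallen}. Let
\[
h_0=\tilde h,\qquad h_{j+1}=\tilde h-\mathcal{B}(a(h_j),a(h_j)),\quad 0\le j<m.
\]
If $\kappa\le1/C_m$, induction on $j$ gives $\|h_j-I\|_0\le c_0$, $h_j=O_\mu(1)$ and $h_{j+1}-h_j=O_\mu(\kappa^{j+1})$. We take $a=a(h_{m-1})$. By \eqref{eq:decomp}, the first two terms in \eqref{eq:quad} add up to $h_{m-1}+\tilde h-h_m=\tilde h+O_\mu(\kappa^m)$.

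The oscillating terms are removed with the other controls. The function
\[
v''=\re\sum_\psi e^{\ii\la\psi}\,\mathcal{V}_\psi\mathcal{S}_\psi F_\psi
\]
is $O_\la(1)$, and $\mathcal{L}v''$ equals the last term of \eqref{eq:quad} up to $O_\la(\kappa^m)$. We set $v=\delta v'-\delta^2v''$. As $\delta\la\le1$, we get $v=O_\la(\delta/\la)$ and
\begin{equation}
\label{eq:sum}
\mathcal{L}v+G(\nabla v)=\delta^2\tilde h+O_\la(\delta\kappa^m+\delta^3\la).
\end{equation}
Finally $P-\tilde P=TQ'$ with $Q'=Q-S_\mu Q$, so that
\[
\Delta_{ij}=\big(\mathcal{L}v+G(\nabla v)\big)_{ij}+Q'_i\cdot\nabla_jv+Q'_j\cdot\nabla_iv.
\]
By \eqref{eq:smooth} we have $\|Q'\|_k\le C\|Q\|_k$, $\|Q'\|_0\le C\mu^{-m}\|Q\|_m$ and $\|h-\tilde h\|_0\le C\mu^{-m}\|h\|_m$. Together with \eqref{eq:sum} and the product estimate in \eqref{eq:smooth}, these give \eqref{eq:s1} and \eqref{eq:s2}.
\end{proof}

\begin{theorem}
\label{thm:exact}
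There is an integer $r_1=r_1(n)$ and, for every $K\ge1$, there are $\delta_0,\sigma\in(0,1)$ depending only on $n$ and $K$, such that the following holds. If $P^\circ$ is an approximate solution of any size $T\in(0,1]$ and of type $(r_1,K,\delta_0,\sigma)$, then there is a smooth $u:M\to\rr^q$ with
\[
G(P^\circ+\nabla u)=I,\qquad \|u\|_0+\|\nabla u\|_0\le T.
\]
\end{theorem}

\begin{proof}
Let $\la_{j+1}=\la_j^{9/8}$, with $\la_0\ge2$ so large that $\sum_j\la_j^{-1}\le\eps_0$. We shall construct bounded functions $v_0,v_1,\ldots$, and we write
\[
Q_j=\sum_{i<j}\nabla v_i,\qquad D_j=T^{-2}\big(I-G(P^\circ+TQ_j)\big),\qquad
\Theta_{j,k}=\frac{\|Q_j\|_k+\|D_j\|_k}{\la_j^k}.
\]
For an integer $d\ge5$, we say that stage $j$ \emph{has exponent} $d$ if
\begin{equation}
\label{eq:stage}
\la_j\ge\bar\la_d,\qquad \|D_j-\la_{j+1}^{-2d}I\|_0\le\frac{\eps_0}2\la_{j+1}^{-2d},\qquad \Theta_{j,54d}\le1.
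\end{equation}
The threshold $\bar\la_d$ is chosen in the next step.

\emph{The inductive step.} Suppose that stage $j$ has exponent $d$ and that $\|Q_j\|_1\le\eps_0$. Choose $d'\in\{d,d+1\}$ and put
\[
\la=\la_{j+1},\quad \mu=\la^{17/18},\quad m=54d,\quad \delta=\la^{-d},\quad \delta'=\la_{j+2}^{-d'},\quad h=\frac{D_j-\delta'^2I}{\delta^2}.
\]
Then $\kappa=\la_j/\mu=\la^{-1/18}$ and $\kappa^m=\la^{-3d}$. If $\bar\la_d$ is large, Lemma~\ref{lem:step} applies and provides $v_j$. We have $D_{j+1}-\delta'^2I=\delta^2h-\Delta$. Hence \eqref{eq:s2} and \eqref{eq:stage} give
\begin{equation}
\label{eq:i1}
\|D_{j+1}-\delta'^2I\|_0\le C_d\,\la^{1-3d}\le C_d\,\la^{-1/2}\delta'^2,
\end{equation}
because $3d-1-\frac94(d+1)\ge\frac12$ for $d\ge5$. From \eqref{eq:s1} we get
\begin{gather}
\Theta_{j+1,k}\le(1+C_{d,k}\la^{-d})\,\la^{-k/9}\,\Theta_{j,k}+C_{d,k}\la^{-d},\label{eq:i2}\\
\|v_j\|_{d-1}+\|\nabla v_j\|_{d-2}\le C_d\la^{-2}.\label{eq:i3}
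\end{gather}
We take $\bar\la_d$ so large that the right hand side of \eqref{eq:i1} is at most $\eps_0\delta'^2/2$, that of \eqref{eq:i2} for $k=54d$ is at most $1$, and that of \eqref{eq:i3} is at most $\la^{-1}$. The last bound, summed over the stages, keeps $\|Q_{j+1}\|_1\le\eps_0$. With the choice $d'=d$, stage $j+1$ has exponent $d$.

\emph{The first stage.} The number $\bar\la_5$ involves finitely many constants of Lemma~\ref{lem:step}. We can thus fix $r_1(n)\ge270$ such that $\bar\la_5$ depends only on $n$ and $K$. We take $\la_0\ge\bar\la_5$, $\delta_0=\la_1^{-5}$ and $\sigma=\eps_0\delta_0^2/2$. By \eqref{eq:a2}, stage $0$ has exponent $5$.

\emph{Convergence.} At each step we choose $d'=d+1$ if the resulting stage has exponent $d+1$, and $d'=d$ otherwise. We claim that the exponents tend to infinity. Suppose that they are eventually equal to $d$, and let $k=54(d+1)$. Then \eqref{eq:i2} implies $\Theta_{j,k}\to0$. Since \eqref{eq:i1} and \eqref{eq:i2} hold for both choices of $d'$, and $\la_j\to\infty$, the choice $d'=d+1$ succeeds for large $j$. This is a contradiction.

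By \eqref{eq:i3}, for each $k$ we have $\|v_j\|_k\le\la_{j+1}^{-1}$ when $j$ is large. Therefore $u=T\sum_jv_j$ is smooth, and it satisfies the stated bound. As $D_j\to0$ uniformly, $G(P^\circ+\nabla u)=I$.
\end{proof}

\section{Construction of strongly regular approximate solutions}
\label{sec:approx}

Fix an integer $r\ge1$ and $\delta_0\in(0,1)$. For a small $t>0$ we define frequencies $\mu_0<\cdots<\mu_L$, starting from the highest one, and amplitudes $a_1,\ldots,a_L$ by
\begin{equation}
\label{eq:freq}
\mu_L=1,\qquad \mu_{k-1}=t\mu_k^3,\qquad T=\mu_0,\qquad a_k=\frac{T}{\mu_k}.
\end{equation}
We also define the constant matrix
\begin{equation}
\label{eq:gamma}
\gamma=(1-T^2\delta_0^2)I-\sum_{k=1}^La_k^2\,\eta^k\otimes\eta^k.
\end{equation}
Since $T\le a_k\le t$, we have $|\gamma-I|\le C(n)t^2$.

Let $f_0:M\to\rr^q$ be a smooth immersion with trivial normal bundle such that
\begin{equation}
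\label{eq:start}
|G(Ef_0)-\gamma|\le tT^2\quad\text{on }M.
\end{equation}
Put $P^0=Ef_0$ and choose a normal frame $N^0$. Given a continuous $\vartheta>0$, we apply Lemma~\ref{lem:scale} with $\Phi=(P^0,N^0)$, order $r_0=r+2L$, accuracy $tT^{r_0+3}$ and $R=1/T$. For derivatives up to order $r_0$ we obtain
\begin{equation}
\label{eq:slow}
\begin{gathered}
X_iP^0,\ X_iN^0,\ b_i,\ X_ix^c_j-\delta_{ij}=O_T(tT^3),\\
X_i\chi_c=O_T(T),\qquad G(P^0)-\gamma=O_T(tT^2).
\end{gathered}
\end{equation}
In this section the symbol $O_\mu$ involves at most $r_0$ derivatives, and \emph{all constants depend only on $n$ and $r$}. The derivatives of $f_0$ have been absorbed in the choice of $\ell$.

\subsection{Oscillations in a non-integrable direction}
A vector $\eta\in\rr^n$ defines, through the frame, a one-form which need not be proportional to a closed one. We can still find a function that behaves like a plane curve without inflection points, traversed in the direction $\eta$.

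\begin{lemma}
\label{lem:profile}
Let $\eta$ be one of the $\eta^l$ and let $T\le\mu\le1$. There are bounded functions $U,U',U'':M\to\cc$ and $Z:M\to\rr$, all of them $O_\mu(1)$, such that $|U''|\ge1/C$ and
\begin{gather*}
X_iU=\mu\eta_iU'+O_\mu(T),\qquad X_iU'=\mu\eta_iU''+O_\mu(T),\\
2X_iZ=\mu\eta_i(1-|U'|^2)+O_\mu(T).
\end{gather*}
\end{lemma}

\begin{proof}
Fix a Diophantine vector $\omega\in\rr^J$ and let $\partial_\omega=\sum\omega_c\partial_{\theta_c}$ on the torus $(\rr/2\pi\mathbb{Z})^J$. By Fourier series, $\partial_\omega$ is invertible on smooth functions of mean zero, and its inverse preserves smooth dependence on parameters. Let $\beta>0$ be a zero of the Bessel function $\mathcal{J}(\beta)=\frac1{2\pi}\int_0^{2\pi}e^{\ii\beta\cos\theta}d\theta$. For $s\in\rr^J\setminus\{0\}$ consider
\[
W(s,\theta)=\exp\Big(\ii\beta\sum_cs_c\cos\theta_c\Big)-\prod_c\mathcal{J}(\beta s_c).
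\]
As a function of $\theta$, it has mean zero and does not vanish identically. Hence the mean $e(s)$ of $|\partial_\omega^{-1}W|^2$ is positive. We define
\[
U''=e^{-1/2}W,\quad U'=\partial_\omega^{-1}U'',\quad U=\partial_\omega^{-1}U',\quad Z=\tfrac12\partial_\omega^{-1}(1-|U'|^2).
\]
These functions do not depend on $\theta_c$ when $s_c=0$. On the compact set $\{s\in[0,1]^J:\max_cs_c=1\}$ we have $|W|=1$, and so $|U''|\ge1/C$.

Now we substitute $s_c=\chi_c$ and $\theta_c=\mu\omega_c\,\eta\cdot x^c$. Outside $\supp\chi_c$ the value of $\theta_c$ is irrelevant, so we get bounded smooth functions on $M$. By \eqref{eq:slow}, $X_is_c=O_T(T)$ and $X_i\theta_c=\mu\omega_c\eta_i+O_T(T)$. The estimates follow from the chain rule.
\end{proof}

\subsection{Raising the rank of the second fundamental form}

\begin{proposition}
\label{prop:approx}
There are $K$ and $t_0>0$, depending only on $n$ and $r$, such that for $t\le t_0$ there exists a bounded $u^\circ:M\to\rr^q$ with
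\[
\|u^\circ\|_0\le K/T,\qquad \|\nabla u^\circ\|_0\le Kt,
\]
for which $P^0+\nabla u^\circ$ is an approximate solution of size $T$ and type $(r,K,\delta_0,Kt)$.
\end{proposition}

\begin{proof}
For $k=1,\ldots,L$ we construct $P^k=P^{k-1}+\nabla u_k$, a normal frame $N^k$ of $P^k$ and a positive function $\rho_k$, all bounded, such that
\begin{gather}
P^k,\ N^k,\ \rho_l,\ 1/\rho_l=O_{\mu_k}(1)\qquad(l\le k),\label{eq:k1}\\
X_jP^k_i=T\sum_{l\le k}\rho_l\,\eta^l_i\eta^l_j\,N^k_l+O_{\mu_k}(tT\mu_k^2),\label{eq:k2}\\
G(P^k)=\gamma+\sum_{l\le k}a_l^2\,\eta^l\otimes\eta^l+O_{\mu_k}(tT^2).\label{eq:k3}
\end{gather}
These estimates are claimed for derivatives up to order $r_0-2k$, since each step differentiates the previous objects twice. For $k=0$ they follow from \eqref{eq:slow}.

Assume that they hold for $k-1$, and abbreviate $P=P^{k-1}$, $N=N^{k-1}$, $\eta=\eta^k$, $\mu=\mu_k$, $a=a_k$ and $\kappa=\mu_{k-1}/\mu$. By \eqref{eq:freq},
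\begin{equation}
\label{eq:rel}
\kappa=t\mu^2,\qquad a\mu=T,\qquad a\le\kappa,\qquad a^2\kappa=tT^2.
\end{equation}
For $z=z_1+\ii z_2\in\cc$ write $\mathbf{N}z=z_1N_k+z_2N_{k+1}$. This makes sense because $k+1\le L+1$. Let $Y=\sum\eta_iP_i^*$. Both $\mathbf{N}$ and $Y$ are $O_{\kappa\mu}(1)$. With the functions of Lemma~\ref{lem:profile} we define
\[
u_k=\frac1\mu\big(a\,\mathbf{N}U+a^2ZY\big).
\]
Using that lemma, \eqref{eq:slow} and $T\le\kappa\mu$, we find
\begin{align}
\nabla_iu_k&=a\eta_i\,\mathbf{N}U'+O_\mu(a\kappa),\label{eq:du}\\
X_j\nabla_iu_k&=T\eta_i\eta_j\,\mathbf{N}U''+O_\mu(T\kappa).\label{eq:ddu}
\end{align}

Put $\rho_k=|U''|$. Let $\hat N$ be the normal frame of $P$ obtained from $N$ by replacing $N_k$ and $N_{k+1}$ with $\mathbf{N}(U''/\rho_k)$ and $\mathbf{N}(\ii U''/\rho_k)$. For $t$ small we can define $N^k=\Gamma(P^k,\hat N)$, and \eqref{eq:du} gives $N^k=\hat N+O_\mu(a)$. Thus \eqref{eq:k1} holds. Adding \eqref{eq:ddu} to \eqref{eq:k2} for $k-1$, and replacing $\hat N$ by $N^k$, we make errors $O_\mu(T\kappa)=O_\mu(tT\mu^2)$. This proves \eqref{eq:k2}.

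It remains to compute the metric. We have $P_i\cdot u_k=\mu^{-1}a^2\eta_iZ$, whence
\[
\nabla_j(P_i\cdot u_k)=\tfrac12a^2\eta_i\eta_j(1-|U'|^2)+O_\mu(a^2\kappa).
\]
The vector $\mathbf{N}U$ is orthogonal to $N_1,\ldots,N_{k-1}$, and therefore to the main term of $X_jP_i$. It follows that
\[
(X_jP_i)\cdot u_k=O_\mu\Big(\frac a\mu\,tT\mu_{k-1}^2+\frac{a^2}\mu\,T\Big)=O_\mu(a^2t\mu_{k-1}^2+a^3)=O_\mu(a^2\kappa).
\]
By \eqref{eq:du}, $\nabla_iu_k\cdot\nabla_ju_k=a^2\eta_i\eta_j|U'|^2+O_\mu(a^2\kappa)$. Combining these three formulas with \eqref{eq:parts},
\[
G(P^k)-G(P)=a^2\,\eta\otimes\eta+O_\mu(a^2\kappa).
\]
The last identity in \eqref{eq:rel} now gives \eqref{eq:k3}.

For $k=L$ we have $\mu_L=1$. In view of \eqref{eq:gamma}, the estimates \eqref{eq:k1}--\eqref{eq:k3} imply \eqref{eq:a1}--\eqref{eq:a3} with $\sigma=Kt$, for some $K=K(n,r)\ge1$. We take $u^\circ=\sum u_k$. Its bounds follow from $a_k/\mu_k\le1/T$ and $a_k\le t$.
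\end{proof}

\section{Isometric embeddings of parallelizable manifolds}
\label{sec:main}

The two preceding sections reduce the exact equation to a uniform inequality.

\begin{theorem}
\label{thm:C0}
For every $n\ge2$ and $\tau>0$ there are a symmetric matrix $\gamma$ with $|\gamma-I|<\tau$ and a number $\epsilon>0$, depending only on $n$ and $\tau$, with the following property. Let $f_0:M\to\rr^q$ be a smooth immersion with trivial normal bundle and $|G(Ef_0)-\gamma|\le\epsilon$ on $M$, and let $\vartheta_0>0$ be continuous. Then there is a smooth isometric immersion $f:(M,g)\to\rr^q$ with
\[
|f-f_0|<\vartheta_0,\qquad |df-df_0|<\tau.
\]
If $f_0$ is an embedding, $f$ can be taken to be an embedding.
\end{theorem}

\begin{proof}
We may assume $\tau\le1/4$. We choose the constants in this order: $r=r_1$ from Theorem~\ref{thm:exact}; $K$ and $t_0$ from Proposition~\ref{prop:approx}; $\delta_0$ and $\sigma$ from Theorem~\ref{thm:exact}; and $t\le\min\{t_0,\sigma/K\}$, small also in terms of $\tau$. Define $T$ and $\gamma$ by \eqref{eq:freq} and \eqref{eq:gamma}, and let $\epsilon=tT^2$.

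Given $f_0$, take the scale of Section~\ref{sec:approx} with $\vartheta=T\vartheta_0/(K+1)$. Proposition~\ref{prop:approx} provides $u^\circ$, and Theorem~\ref{thm:exact} applied to $Ef_0+\nabla u^\circ$ provides $u$. The map $f=f_0+\ell(u^\circ+u)$ satisfies $G(Ef)=I$, $|f-f_0|<\vartheta_0$ and $|df-df_0|\le C(n)(K+1)t<\tau$.

Suppose now that $f_0$ is an embedding. Then $d(x,x')=|f_0(x)-f_0(x')|$ induces the topology of $M$, and $df_0$ multiplies lengths by at least $3/4$. Each point has a compact neighborhood $V$ on which every smooth $f$ with $|df-df_0|<1/4$ is injective. Indeed, it is enough to take a coordinate ball on which $g$ and $df_0$ are almost constant. Let $\bar r(x)$ be the supremum of the radii, at most $1$, of the $d$-balls centered at $x$ that lie in one of these sets $V$. The function $\bar r$ is positive and $1$-Lipschitz for $d$, and we may assume $\vartheta_0\le\bar r/8$.

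If $d(x,x')\ge\bar r(x)/2$, then $\bar r(x)+\bar r(x')\le5d(x,x')$, so that
\[
|f(x)-f(x')|\ge\tfrac38\,d(x,x')\ge\tfrac3{16}\,\bar r(x).
\]
All the other points $x'$ lie, together with $x$, in a compact set on which $f$ is injective. Hence $f$ is injective and its inverse is continuous.
\end{proof}

We recall the theorem of Nash \cite{Nash54}. Let $(M,g')$ be a smooth Riemannian $n$-manifold, closed or open, and let $F:M\to\rr^k$, $k\ge n+2$, be a smooth embedding with $dF\cdot dF<g'$. Then $(M,g')$ has a $C^1$ isometric embedding into $\rr^k$. For closed $M$ it can be chosen uniformly as close to $F$ as desired. If $k\ge2n+1$, a $C^1$ isometric embedding always exists.

\begin{theorem}
\label{thm:main}
Let $(M,g)$ be a smooth parallelizable Riemannian manifold of dimension $n$, possibly with boundary, and let $q=n(n+1)/2+1$. Then $(M,g)$ has a smooth isometric embedding into $\rr^q$. If $M$ is closed and $n\ge2$, every smooth embedding $F:M\to\rr^q$ with $dF\cdot dF\le g$ is a uniform limit of smooth isometric embeddings.
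\end{theorem}

\begin{proof}
The case $n=1$ is elementary. If there is a boundary, we attach an open collar and extend the metric. So we may assume that $n\ge2$ and that $M$ has no boundary. Fix an orthonormal frame and $0<\tau\le1/4$. Let $\gamma$ and $\epsilon$ be given by Theorem~\ref{thm:C0}, and let $g'$ be the metric with $g'(E_i,E_j)=\gamma_{ij}$.

We check that $(M,g')$ has a $C^1$ isometric embedding into $\rr^q$. For $n\ge3$ this holds because $q\ge2n+1$. For $n=2$ the surface $M$ is orientable, so it has a proper smooth embedding $F_1$ into $\rr^3$, by the classification of surfaces \cite{Richards}. Choose a rotationally symmetric diffeomorphism $\Psi$ from $\rr^3$ onto the complement of a pole in $S^3\subset\rr^4$. We can make the distance from $\Psi(y)$ to that pole, and its derivative, decay as fast as we wish when $|y|\to\infty$. As $F_1$ is proper, we can thus make $d(\Psi\circ F_1)$ bounded with respect to $g'$. Nash's theorem then applies to a small multiple of $\Psi\circ F_1$.

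In the strong $C^1$ topology, embeddings form an open set and smooth maps are dense \cite[Chapter 2]{Hirsch}. Hence there is a smooth embedding $f_0$ with $|G(Ef_0)-\gamma|\le\epsilon$. Its normal bundle is stably trivial, since $TM$ is trivial. For $n\ge3$ its rank exceeds $n$, so it is trivial. For $n=2$ it is an oriented plane bundle with zero Euler class. Indeed, $H^2(M;\mathbb{Z})=0$ if $M$ is open, and a closed oriented surface embedded in $\rr^4$ has self-intersection zero. So it is trivial in this case too, and Theorem~\ref{thm:C0} gives the required embedding.

For the last statement, note that $g'>(1-\tau)g$. We can therefore start the construction from $(1-\tau)F$. Each of the three approximations above is uniformly as close as we like, and $\tau$ is arbitrary.
\end{proof}

\subsection{Some examples}

\begin{example}
Orientable three-manifolds are parallelizable. Therefore each of them, with any smooth metric, embeds smoothly and isometrically into $\rr^7$. The general bound of \cite{Gunther} gives $\rr^{14}$.
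\end{example}

\begin{example}
Theorem~\ref{thm:main} applies to arbitrary smooth metrics on tori, on Lie groups and on domains of $\rr^n$, and so to all Cartan--Hadamard manifolds. In any complete Riemannian manifold it applies to the complement of the cut locus of a point, which is an open set of full measure.
\end{example}

\begin{example}
Every open orientable surface and every two-dimensional torus, with any smooth metric, embeds smoothly and isometrically into $\rr^4$. The hyperbolic plane and the flat torus show that $\rr^4$ cannot be replaced by $\rr^3$.
\end{example}

\begin{remark}
The frame is an essential part of the construction. Condition \eqref{eq:a3} requires $L$ global one-forms with independent squares and $L$ orthonormal normal fields. A general manifold carries neither, so extending Theorem~\ref{thm:main} to it would require a different model for the second fundamental form.
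\end{remark}

\end{document}
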